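# The Goldman Lie algebra determines the surface

Claude

*Autonomous unpublished manuscript*

**Abstract.** We characterize simple closed curves and their intersection numbers in terms of the abstract Goldman Lie algebra, without using its basis of loops. It follows that this Lie algebra determines a compact oriented surface of negative Euler characteristic up to homeomorphism. For closed surfaces we determine exactly how automorphisms act on simple curves, and we recover the mapping class group. We also prove that the Goldman Lie algebra of a closed surface of genus at least two is not finitely generated, which answers a question of Chas and of Kawazumi–Kuno–Toda. Finally, we construct an infinite-dimensional family of automorphisms that fix every simple curve.

## 1. Introduction

Let $\Bbbk$ be a field of characteristic zero. Let $S$ be a compact connected oriented surface with $\chi(S)<0$, and put $\pi=\pi_1S$ and $H=H_1(S;\mathbb Z)$. Fix a hyperbolic metric with geodesic boundary. A *class* is a free homotopy class of oriented loops. A *curve* is a simple closed geodesic in the interior of $S$, and a *multicurve* is a set of disjoint curves.

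The Goldman Lie algebra $\hat{\mathfrak g}(S)$ has the classes as a basis. Its bracket is
$$[x,y]=\sum_{p\in x\cap y}\varepsilon_p\,x_py_p ,$$
where $x_py_p$ is the product of the two loops based at $p$ [G2]. Its center is spanned by the trivial and peripheral classes [E, Ka]. The other classes span a subalgebra $\mathfrak g=\mathfrak g(S)$ (see §2.1). Thus $\mathfrak g\cong\hat{\mathfrak g}/\text{center}$, and an isomorphism between two algebras $\hat{\mathfrak g}$ induces one between the algebras $\mathfrak g$.

For closed $S$, Vaintrob [V] identified the string topology BV algebra of Chas and Sullivan [CS] with $HH^*(\Bbbk\pi)$ and expressed its operations through this bracket. In that description, $\mathfrak g$ is the image of the BV operator on $H_0(LS)$. We ask how much of the manifold can be recovered from the algebra. The problem of recognizing embedded loops algebraically was the original motivation for string topology (see the introduction of [C]).

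### Previous results

Goldman [G2] and Chas [C] showed that the bracket with a simple curve detects disjointness and intersection numbers. Chas–Krongold [CKr] and Chas–Gadgil [CG] detected simplicity by counting terms in brackets of powers. Chas [C, §12] showed that permutations of the basis compatible with the bracket and with reversal of loops act on simple curves as mapping classes. Gadgil [Ga] proved that a homotopy equivalence preserving the bracket is homotopic to a homeomorphism. See [CKa] for a recent account. All of these results use the basis of loops, so none applies to an abstract isomorphism.

Finite generation is a question of Chas (see [Ta]) and of Kawazumi–Kuno–Toda [KKT]. Kawazumi and Kuno [KK, §8] also ask, for one boundary component, whether the abelianization is finite-dimensional. Over $\mathbb Q$, finite generation is known for the torus and for the homological quotient of the algebra of a closed surface [KKT, Ta].

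### New results

Let $I_m\subset\Bbbk[P_1,P_2,\dots]$ be the ideal of relations among the polynomials $P_j=\sum_{i=1}^m(t_i^j-s_i^j)$. The following definition makes sense in any Lie algebra.

**Definition.** A *twist sequence* is a sequence $(x_j)_{j\ge1}$ of commuting elements such that, when $P_j$ acts as $\frac1j\operatorname{ad}x_j$, every element of the Lie algebra is killed by some $I_m$. A *twist element* is a nonzero member of a twist sequence.

For a curve $\gamma$, put $A_\gamma=\operatorname{span}\{\gamma^j:j\ne0\}$. For $0\neq y\in\mathfrak g$, let $i(\gamma,y)$ be the largest geometric intersection number of $\gamma$ with a term of $y$.

**Theorem A.**

1. Every twist element of $\mathfrak g(S)$ is a linear combination of powers of disjoint curves.
2. Let $Z$ be maximal among the centralizers of twist elements. The twist elements with centralizer $Z$ span a subspace $A_\gamma$, and every $A_\gamma$ arises in this way.
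3. The number $i(\gamma,y)$ is the largest number of elements of $A_\gamma$ that are algebraically independent modulo the annihilator of $y$ in $\operatorname{Sym}A_\gamma$.

**Theorem B.** Let $\varphi:\mathfrak g(S)\to\mathfrak g(S')$ be any isomorphism of Lie algebras. Then there is a homeomorphism $f:S\to S'$ such that
$$\varphi(A_\gamma)=A_{f\gamma}\quad\text{and}\quad i(f\gamma,\varphi y)=i(\gamma,y)$$
for all curves $\gamma$ and all $y\ne0$. In particular, the abstract Goldman Lie algebra is a complete homeomorphism invariant of $S$.

Now let $S$ be closed, of genus $g\ge2$, and let $\tilde H$ be the first integral homology of its unit tangent bundle. Write $\vec y\in\tilde H$ for the tangent lift of the geodesic $y$. There are three kinds of *standard automorphisms*:

- $y\mapsto\deg(f)\,f(y)$, for $f$ in the extended mapping class group $\operatorname{Mod}^\pm(S)$;
- the reversal $\iota:y\mapsto y^{-1}$;
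- $y\mapsto\chi(\vec y)\,y$, for $\chi\in\operatorname{Hom}(\tilde H,\Bbbk^\times)$.

They generate the group $\mathcal G=\operatorname{Hom}(\tilde H,\Bbbk^\times)\rtimes(\operatorname{Mod}^\pm(S)\times\langle\iota\rangle)$.

**Theorem C.** Let $S$ be closed. Every automorphism of $\mathfrak g(S)$ agrees with a unique element of $\mathcal G$ on all powers of curves. Thus
$$\operatorname{Aut}\mathfrak g(S)=K_0\rtimes\mathcal G,$$
where $K_0$ is the group fixing every $A_\gamma$ pointwise. Moreover, $\operatorname{Aut}\mathfrak g(S)$ has a largest normal subgroup acting locally finitely on $\mathfrak g$. The quotient by it is $\operatorname{Mod}^\pm(S)$ if $g\ge3$, and is $\operatorname{Mod}^\pm(S)$ modulo the hyperelliptic involution if $g=2$.

**Theorem D.** Let $S$ be closed. Then $\mathfrak g/[\mathfrak g,\mathfrak g]$ is infinite-dimensional, so neither $\mathfrak g$ nor $\hat{\mathfrak g}$ is finitely generated. The group $K_0$ contains the exponentials of an infinite-dimensional space of locally nilpotent derivations.

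When $\partial S\neq\emptyset$, the abelianization of $\hat{\mathfrak g}$ is infinite-dimensional simply because the center splits off, so the closed case is the substantial one. Theorem D also shows that Theorem C cannot be extended from simple curves to all loops. We do not determine $K_0$ completely.

Theorem C is analogous to results of Auroux–Smith on Fukaya categories [AS] and of Marché–Simon on $SL_2$-character varieties [MS]. Our main step is Theorem 6, a converse to Goldman's description of twist flows. It says that if the Hamiltonian flow of $x$ on every $GL_n$-character variety is given by exponential polynomials, then the terms of $x$ are powers of disjoint curves. The use of all ranks $n$ at once follows Etingof [E].

Standard facts about curves and mapping class groups can be found in [FM].

## 2. Twisting along a multicurve

### 2.1 Crossing axes

Suppose that $a,b\in\pi$ have crossing axes. Let $I$ be the closed arc at infinity that joins their attracting fixed points and avoids their repelling ones. Both elements map $I$ into itself, and $ab$ maps it into its interior. The same holds for their inverses and the arc joining the repelling points. Hence $ab$ is hyperbolic and its axis crosses that of $a$. In particular, $ab$ is neither trivial nor peripheral. Computing brackets with geodesics now shows that $\mathfrak g$ is a subalgebra.

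For closed $S$, the fundamental group of the unit tangent bundle is the group of lifts of elements of $\pi$ to the universal cover of the circle at infinity. The tangent lift of the geodesic of $a$ is the lift $\tilde a$ that has fixed points. Both $\tilde a$ and $\tilde b$ map each lift of $I$ into itself, so $\tilde a\tilde b=\widetilde{ab}$. Therefore $y\mapsto\vec y$ is a grading of $\mathfrak g$. This justifies the third kind of standard automorphism.

### 2.2 Twisting modules

Let $\Gamma$ be an oriented multicurve. The *type* $\tau$ of a class records the numbers of positive and negative crossings of its geodesic with each component of $\Gamma$, counted with multiplicity. Let $M_\tau\subset\mathfrak g$ be the span of the classes of type $\tau$.

Suppose that $\tau$ has $m$ crossings in all. Fix labels $l=1,\dots,m$, each with a prescribed component $\gamma(l)$ and sign $\varepsilon_l$. Let $\tilde M_\tau$ have as a basis the classes of type $\tau$ with compatibly labelled crossings. Let $t_l$ be the operator that inserts a copy of $\gamma(l)$ at crossing $l$.

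By the conjugacy theorem for graphs of groups, a class with $m>0$ is a cyclic sequence of $m$ essential arcs in the cut surface. The arcs are taken relative to base points on $\Gamma$, and modulo moving a power of a component of $\Gamma$ from the end of one arc to the start of the next. (This is the description used in [C].) Twisting at the two ends of an essential arc is a free action of $\mathbb Z^2$, because distinct lifts of components of $\Gamma$ have stabilizers that meet trivially. Hence the $t_l$ define a free action of $\mathbb Z^{2m}/\mathbb Z^m=\mathbb Z^m$ on labelled classes.

So $\tilde M_\tau$ is a free module over $R=\Bbbk[t_1^{\pm1},\dots,t_m^{\pm1}]$. Let $\mathfrak S$ be the finite group of relabellings. Then $M_\tau=(\tilde M_\tau)_{\mathfrak S}\cong\tilde M_\tau^{\mathfrak S}$ is torsion-free over $R^{\mathfrak S}$. By the definition of the bracket,
$$\operatorname{ad}\gamma^j\ \text{ acts on }M_\tau\text{ as }\ j\sum_{\gamma(l)=\gamma}\varepsilon_lt_l^j\qquad(\gamma\in\Gamma).\tag{1}$$

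When $\Gamma=\{\gamma\}$, we write $M_{p,q}$ for the type with $p$ positive and $q$ negative crossings. We write $\mathfrak p_{p,q}$ for the kernel of the map $\operatorname{Sym}A_\gamma\to R$ given by (1).

**Lemma 1.**

(a) Suppose that $x=\sum_{\gamma\in\Gamma}x_\gamma$ with $0\ne x_\gamma\in A_\gamma$. The centralizer of $x$ is the span $Z(\Gamma)$ of the classes that do not cross $\Gamma$.

(b) The fraction field of $\operatorname{Sym}A_\gamma/\mathfrak p_{p,q}$ is $\operatorname{Frac}(R)^{\mathfrak S}$, which has transcendence degree $p+q$. The annihilator of $y\in\mathfrak g$ is the intersection of the $\mathfrak p_{p,q}$ over the types occurring in $y$.

(c) For each oriented curve $\gamma$, the sequence $(\gamma^j)_{j\ge1}$ is a twist sequence.

*Proof.* By (1), $x$ acts on each $M_\tau$ with $m>0$ as a nonzero element of $R^{\mathfrak S}$. This gives (a).

The Taylor coefficients of $\prod_l(1-t_lz)^{-\varepsilon_l}$ are polynomials in the sums $\sum_l\varepsilon_lt_l^j$. Its reduced numerator and denominator are therefore defined over the field that these sums generate. This gives the first claim of (b), and torsion-freeness gives the second.

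For (c), setting variables equal to zero shows that $I_m$ kills $M_{p,q}$ when $p,q\le m$. ∎

## 3. Flows on character varieties

### 3.1 Exponential polynomials

Let $D$ be a $\Bbbk$-derivation of an algebraically closed field $L\supset \Bbbk$, and put $C=\ker D$. Call $f\in L$ *$D$-finite* if it is killed by a nonzero polynomial in $D$ over $C$. By the Wronskian criterion, this is equivalent to
$$\det(D^{i+j}f)_{0\le i,j\le r}=0\quad\text{for some }r.\tag{2}$$
Condition (2) makes sense in any differential domain, and it passes to quotient domains.

It also passes to leading parts. Suppose that a domain is graded by $\mathbb R$, and that $D=\bar D+\text{lower terms}$ and $f=\bar f+\text{lower terms}$, with $\bar D$ and $\bar f$ homogeneous. Taking the top component of (2) gives
$$f\text{ is }D\text{-finite}\ \Longrightarrow\ \bar f\text{ is }\bar D\text{-finite}.\tag{3}$$

**Lemma 2.** Let $E(D)\subset L$ be the set of $D$-finite elements.

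(a) $E(D)$ is a ring, integrally closed in its fraction field.

(b) Every unit $f$ of $E(D)$ satisfies $D(Df/f)=0$.

(c) Let $O\subset O'\subset L$ be finitely generated $D$-stable $\Bbbk$-algebras, with $O'$ finite over $O$. If $O\subset E(D)$, then $O'\subset E(D)$.

*Proof.* The field $C$ is algebraically closed, so $E(D)$ is the direct sum of the generalized eigenspaces of $D$ over $C$. The generalized kernel $N$ is either $C$ or $C[u]$ with $Du=1$. Each nonzero generalized eigenspace is $Ne$ for an eigenvector $e$, and the eigenvalues form a subgroup of $C$. Thus $E(D)$ is a directed union of Laurent polynomial rings
$$E_0=N[e_1^{\pm1},\dots,e_r^{\pm1}],$$
where the $e_i$ are eigenvectors with $\mathbb Q$-independent eigenvalues. This proves (a) and (b).

For (c), choose $E_0\supset O$ and put $B=E_0O'$. A nonzero $D$-stable ideal of $E_0$ contains an eigenvector, so it is the unit ideal. The module $\Omega_{B/E_0}$ is finitely generated and torsion over $E_0$, and $D$ acts on it by the Lie derivative. Its annihilator is therefore a nonzero $D$-stable ideal, so $\Omega_{B/E_0}=0$.

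Thus the domain $B$ is a finite unramified extension of the normal domain $E_0$, and so it is étale over $E_0$. In characteristic zero, a connected finite étale cover of $\mathbb G_m^r$ or of $\mathbb A^1\times\mathbb G_m^r$ is dominated by a cover obtained by extracting roots of the coordinates $e_i$. Roots of eigenvectors are eigenvectors. Hence $B\subset E(D)$. ∎

### 3.2 Character rings

The variety $\operatorname{Hom}(\pi,GL_n)$ is irreducible; for closed $S$ this is proved in [RBC]. Let $O_n=O_n(S)$ be the domain of functions on it generated by the traces $\operatorname{tr}y$. It is finitely generated [P].

The ring $O_n$ carries Goldman's Poisson bracket $\{\operatorname{tr}x,\operatorname{tr}y\}=\operatorname{tr}[x,y]$. Indeed, inserting a loop $x$ with signs at its crossings with a based loop defines a derivation $\sigma_x$ of $\Bbbk\pi$ (see [KK]). This induces the derivation $D_x=\{\operatorname{tr}x,\cdot\}$ of $O_n$. Tensoring representations with characters makes $O_n$ an $H$-graded Poisson algebra.

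Surface groups and free groups are conjugacy separable [St], and the characters of a finite group span its class functions. Hence for each $y\ne0$ we have $\operatorname{tr}y\ne0$ in some $O_n$. Taking a direct sum of copies of a representation, we may assume that $n\geq3$.

Fix $n$ and an oriented multicurve $\Gamma$. Let $L$ be an algebraic closure of $\operatorname{Frac}O_n$. Derivations and the Poisson bracket extend uniquely to $L$. Let $\lambda_1,\dots,\lambda_N\in L$, where $N=n|\Gamma|$, be the eigenvalues of the components of $\Gamma$. We write $i\in\gamma$ when $\lambda_i$ belongs to $\gamma$.

**Lemma 3.**

(a) The eigenvalues belonging to each $\gamma$ are distinct. If $n\ge3$, the elements $\lambda_i^j$, for $1\le i\le N$ and $j\ne0$, are linearly independent over $\Bbbk$.

(b) The $H$-grading of $O_n$ refines to an $(H\times\mathbb Z^N)$-grading of a Poisson subalgebra $L'\subset L$ containing $O_n$. For $i\in\gamma$, the element $\lambda_i$ has degree $([\gamma],0)$. If $f$ has degree $(h,w)$, then $\{\lambda_i,f\}=w_i\lambda_if$, and hence
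$$D_{\gamma^j}f=j\Big(\sum_{i\in\gamma}w_i\lambda_i^j\Big)f.\tag{4}$$

(c) Each $\operatorname{tr}y$ is a finite sum of elements that satisfy (4) for some $w$ and that are $\Bbbk(\lambda_1,\dots,\lambda_N)$-linear combinations of traces.

*Proof.* (a) We may assume that $n\ge2$. Let $\mathbb T\subset\mathbb G_m^N$ be the torus defined by $\prod_{i\in\gamma}z_i=1$ for each $\gamma$. Extend $\Gamma$ to a pants decomposition. Assign arbitrary regular semisimple conjugacy classes in $SL_n(\bar\Bbbk)$ to its curves and to the components of $\partial S$.

Sourour's theorem [So] says that a nonscalar invertible matrix is a product of two matrices with prescribed eigenvalues, subject only to the determinant condition. So the assignment is realized on each pair of pants, and these representations can be glued. Hence a dense subset of $\mathbb T$ consists of spectra of representations.

Suppose that a Laurent polynomial $F$ over $\Bbbk$ vanishes at $(\lambda_i)$. The product of its translates under $\prod_\gamma S_n$ is symmetric and represents zero in $O_n$. That product therefore vanishes on $\mathbb T$. Since $\mathbb T$ is irreducible and permutation invariant, $F$ vanishes on $\mathbb T$. Now the characters $z_i$ of $\mathbb T$ are distinct, and for $n\ge3$ so are all the $z_i^j$ with $j\neq0$. This proves (a).

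(b) and (c). The traces of powers of components of $\Gamma$ Poisson commute, so the $\lambda_i$ do too. Thus the operators $\partial_i=\lambda_i^{-1}\{\lambda_i,\cdot\}$ are commuting Poisson derivations, and $D_{\gamma^j}=j\sum_{i\in\gamma}\lambda_i^j\partial_i$.

Let $y$ be a labelled class. By Cayley–Hamilton and (a), there is a unique expansion
$$\operatorname{tr}(t^ay)=\sum_\nu c_\nu\prod_l\lambda_{\nu(l)}^{a_l}\qquad(a\in\mathbb Z^m),$$
where $\nu$ assigns to each crossing $l$ an index in $\gamma(l)$. Vandermonde inversion expresses each $c_\nu$ as a $\Bbbk(\lambda_1,\dots,\lambda_N)$-linear combination of traces. Apply $D_{\gamma^j}$ to the expansion, use (1), and invert another Vandermonde matrix. This gives
$$\partial_ic_\nu=\Big(\sum_{\nu(l)=i}\varepsilon_l\Big)c_\nu ,$$
which proves (c).

Each $\xi\in\operatorname{Hom}(H,\mathbb Z)$ acts on $L$ as a Poisson derivation, extending the grading derivation of $O_n$. It satisfies $\xi\lambda_i=\xi(\gamma)\lambda_i$ for $i\in\gamma$, so it commutes with every $\partial_i$. For (b), take $L'$ to be the span of the joint eigenvectors of the $\xi$ and the $\partial_i$ with eigenvalues in $H\times\mathbb Z^N$. ∎

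### 3.3 Tame elements

Call $x\in\mathfrak g$ *tame* if every element of every $O_n$ is $D_x$-finite. By Lemma 2(a), it is enough to check this on traces.

Write $x=\sum_{h\in H}x_h$ for the decomposition by homology class. Call $x_h$ *extreme* if $h$ is a vertex of the convex hull of $\{h':x_{h'}\ne0\}$.

**Lemma 4.**

(a) Twist elements are tame.

(b) An extreme component of a tame element is tame.

(c) Suppose that $x$ is tame and that no term of $x$ crosses the multicurve $\Gamma$. Then $x-v$ is tame for every $v\in\bigoplus_{\gamma\in\Gamma}A_\gamma$.

(d) Let $S'\to S$ be a connected double cover to which every term of a tame element $x$ lifts. Let $x'\in\mathfrak g(S')$ be obtained by replacing each term by the sum of its two lifts. Then $x'$ is tame.

*Proof.* (a) We first describe the zeros $(p_j)$ of $I_m$ over an algebraically closed field. Write
$$\exp\Big(\sum_j p_jz^j/j\Big)=\sum_k h_kz^k.$$
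The condition that the matrix $(h_{i+j+1})_{i,j\ge0}$ has rank at most $m$ is given by elements of $I_m$. By Kronecker's criterion, the series is therefore a quotient of polynomials of degree at most $m$. So every zero of $I_m$ has the form $p_j=\sum_{i=1}^m(t_i^j-s_i^j)$.

The sequences $(\lambda^j)_{j\ge1}$ with $\lambda\ne0$ are linearly independent. Consequently a finite-dimensional space of sequences contains only finitely many zeros of $I_m$.

Let $(x_j)$ be a twist sequence. Let $P_j=D_{x_j}/j$ act on $\operatorname{Frac}O_n$, with joint field of constants $C_0$. The $P_j$ span a finite-dimensional space over $\operatorname{Frac}O_n$. Choose a basis $P_{j_1},\dots,P_{j_r}$ of it and write $P_j=\sum_ic_{ji}P_{j_i}$. Since the $P_j$ commute, every $c_{ji}$ lies in $C_0$.

The annihilator of $\operatorname{tr}y$ in $C_0[P_1,P_2,\dots]$ contains these linear relations and some $I_m$. The quotient by it is thus a finitely generated $C_0$-algebra with finitely many geometric points. It is therefore finite-dimensional, and $\operatorname{tr}y$ is $P_j$-finite for each $j$.

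(b) Grade $O_n$ by a linear functional on $H$ whose maximum on $\{h':x_{h'}\neq0\}$ is attained only at the given vertex. Then apply (3) to the trace of each class.

(c) The derivations $D_x$ and $D_v$ commute, and both kill the $\lambda_i$. Let $c$ be one of the summands in Lemma 3(c). It is $D_x$-finite, and $D_vc=\mu c$ for some $\mu\in\Bbbk[\lambda_i^{\pm1}]$.

Let $Q$ be the monic polynomial of least degree over $\ker D_x$ with $Q(D_x)c=0$. Apply $D_v-\mu$ to this equation. By minimality, $D_v$ kills the coefficients of $Q$. Hence $Q(D_x-D_v+\mu)c=0$, and the coefficients of this equation are constants for $D_x-D_v$.

(d) Induction of representations gives a homomorphism $O_{2n}(S)\to O_n(S')$ sending $\operatorname{tr}y$ to $\operatorname{tr}y'$, where $y'=0$ if $y$ does not lift. Since all terms of $x$ lift, we have $[x,y]'=[x',y']$. So the homomorphism intertwines $D_x$ and $D_{x'}$. By (2), its image $O$ consists of $D_{x'}$-finite elements.

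The eigenvalues of an element of $\pi_1S'$ in a representation occur among its eigenvalues in the induced representation. Thus $O_n(S')$ is integral over $O$, hence finite over it. Now apply Lemma 2(c). ∎

The next lemma is the central step.

**Lemma 5.** Let $x$ be tame. Suppose that an extreme component has the form $x_h=\sum_{\gamma\in\Gamma}f_\gamma(\gamma)$, where $\Gamma$ is a multicurve and the $f_\gamma$ are nonzero Laurent polynomials without constant term. Then no term of $x$ crosses $\Gamma$.

*Proof.* Suppose that some term crosses $\Gamma$. By Lemma 1(a), $[\gamma,x]\ne0$ for some $\gamma\in\Gamma$. Choose $n\ge3$ with $\operatorname{tr}[\gamma,x]\ne0$ in $O_n$.

Consider the Newton polytope of $X=\operatorname{tr}x$ for the grading of Lemma 3(b). The only component of $X$ over $h$ is $X_0=\operatorname{tr}x_h$. It has degree $(h,0)$, and it is nonzero by Lemma 3(a). So $(h,0)$ is a vertex of the polytope. By (4), the polytope is not contained in $H_{\mathbb R}\times0$. Some edge leaving $(h,0)$ therefore has primitive direction $(h',w)$ with $w\ne0$. Necessarily $h'\ne0$.

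Grade $L'$ by a real linear functional whose maximum on the polytope is attained exactly on this edge. The leading part of $X$ is then
$$\bar X=\sum_{k\ge0}X_k,\qquad\deg X_k=(h+kh',kw).$$
Put $\bar D=\{\bar X,\cdot\}$ and $E=E(\bar D)$. By (3), the leading part of every element of $O_n$ lies in $E$. Let $d$ be the least positive index with $X_d\ne0$.

*We claim that $U=\prod_i\lambda_i^{w_i}$ is a unit of $E$.*

Since $h'\ne0$, the element $X_d$ is the leading part of $\operatorname{tr}x_{h+dh'}$. Likewise, $D_{\gamma^j}X_d$ is either zero or the leading part of $\operatorname{tr}[\gamma^j,x_{h+dh'}]$. Both lie in $E$, so (4) gives
$$\sum_{i\in\gamma}w_i\lambda_i^j\in\operatorname{Frac}E\qquad(\gamma\in\Gamma,\ j\ge1).$$
The rational function $\prod_i(1-\lambda_iz)^{w_i}$ is therefore defined over $\operatorname{Frac}E$. Its leading coefficient at infinity is $\pm U$, so $U\in\operatorname{Frac}E$.

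The coefficients of the characteristic polynomials of the $\gamma^{\pm1}$ are homogeneous elements of $O_n$, so they lie in $E$. Hence $U$ and $U^{-1}$ are integral over $E$. The claim follows from Lemma 2(a).

Put $Y=\sum_k kX_k$. By Lemma 3(b), $\bar D\lambda_i=-w_i\lambda_iY$. Therefore
$$\bar DU/U=-\Big(\sum_iw_i^2\Big)Y .$$
Lemma 2(b) now gives $\{\bar X,Y\}=0$. The component of this equation in degree $(2h+dh',dw)$ says that $\{X_0,X_d\}=0$. By (4), this means that
$$\sum_{\gamma\in\Gamma}\sum_{i\in\gamma}w_i\,\lambda_if_\gamma'(\lambda_i)=0 .$$
Since $w\ne0$, this contradicts Lemma 3(a). ∎

**Theorem 6.** Every tame element is a linear combination of powers of disjoint curves.

*Proof.* A *crossing pair* of $x$ is a pair $(a,b)$ of elements of $\pi$ that have crossing axes and represent terms of $x$, possibly the same term. There are finitely many crossing pairs up to simultaneous conjugation. We must show that a tame element has none.

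First we show that *if a tame $x$ has a crossing pair, then some component $x_h$ is tame and has a crossing pair.* We induct on the number of components. An extreme component $x_h$ is tame by Lemma 4(b). If it has a crossing pair, we are done. Otherwise it has the form required in Lemma 5, so no term of $x$ crosses it. Then $x-x_h$ retains all the crossing pairs of $x$, has fewer components, and is tame by Lemma 4(c).

Now suppose that the theorem fails. The group $\pi$ is residually a finite $2$-group [B], and the two elements of a crossing pair do not commute. So there exist a surface $S$, a tame $x\in\mathfrak g(S)$ with a crossing pair, and a surjection $\pi\to G$ onto a finite $2$-group such that every crossing pair of $x$ has noncommuting images. Choose these data with $|G|$ minimal. By the previous paragraph, we may assume that all terms of $x$ are homologous.

The group $G$ is nonabelian, so it maps onto $(\mathbb Z/2)^2$. Hence some surjection $\theta:G\to\mathbb Z/2$ kills all terms of $x$. Let $S'$ be the corresponding double cover.

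The element $x'$ is tame by Lemma 4(d). Lifts of distinct classes are distinct, so no terms cancel in $x'$. Thus $x'$ has the same crossing pairs as $x$, now viewed in $\pi_1S'$. The quotient $\pi_1S'\to\ker\theta$ contradicts the minimality of $|G|$. ∎

## 4. Proofs of Theorems A and B

**Proof of Theorem A.** Part 1 follows from Lemma 4(a) and Theorem 6.

By Lemma 1(a), a twist element supported on a multicurve $\Gamma$ has centralizer $Z(\Gamma)$. If $\gamma\notin\Gamma$, some curve crosses $\gamma$ without crossing $\Gamma$. Hence $Z(\Gamma)\subset Z(\Gamma')$ if and only if $\Gamma'\subset\Gamma$. Every $\gamma^j$ with $j\neq0$ is a twist element by Lemma 1(c). So the maximal centralizers are the $Z(\gamma)$, and part 2 follows.

Part 3 follows from Lemma 1(b), because elements are algebraically independent modulo a finite intersection of primes exactly when they are independent modulo one of those primes. ∎

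**Proof of Theorem B.** By Theorem A, there is a bijection $\gamma\mapsto\gamma'$ between the curves of $S$ and those of $S'$ such that $\varphi(A_\gamma)=A_{\gamma'}$ and $i(\gamma',\varphi y)=i(\gamma,y)$. It preserves intersection numbers of curves, since
$$i(\gamma,\delta)=\min\{i(\gamma,y):0\ne y\in A_\delta\}.$$

Suppose that $S$ has genus $g$ and $b$ boundary components. Then $3g-3+b$ is the largest size of a multicurve. Also, $g$ is the largest number of mutually disjoint pairs of curves in which the two curves of each pair meet once. So $S$ and $S'$ are homeomorphic.

If $3g-3+b\ge2$, the Ivanov–Korkmaz–Luo theorem [I, L] says that every automorphism of the curve complex preserving the set of separating curves is induced by a homeomorphism. Our bijection preserves that set, because a curve is separating exactly when it meets no curve exactly once.

If $3g-3+b=1$, the bijection is an automorphism of the Farey graph, and all of these are induced by homeomorphisms. A pair of pants has no curves, so there is nothing more to prove in that case. ∎

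## 5. Proof of Theorem C

Let $S$ be closed and let $\varphi\in\operatorname{Aut}\mathfrak g$. By Theorem B, after composing with a standard automorphism we may assume that $\varphi(A_\gamma)=A_\gamma$ for all $\gamma$.

We will use the following observation. Suppose that the induced automorphism of $\operatorname{Sym}A_\gamma$ preserves $\mathfrak p_{p,q}$. By Lemma 1(b), it induces an automorphism $\Theta$ of $\operatorname{Frac}(R)^{\mathfrak S}$. Let $\varphi_{p,q}$ be $\varphi$ followed by the projection to $M_{p,q}$. Then
$$\varphi_{p,q}(ry)=\Theta(r)\,\varphi_{p,q}(y)\qquad(r\in R^{\mathfrak S},\ y\in M_{p,q}).\tag{5}$$
To see this, write $r=U/V$ with $U,V\in\operatorname{Sym}A_\gamma$, apply $\varphi$ to the equation $V\cdot ry=U\cdot y$, and use torsion-freeness.

If $\varphi(\gamma^j)=\kappa^j\gamma^j$ for all $j$, then (5) applies to every type, with $\Theta(r)(t)=r(\kappa t)$. Note also that $\prod_l t_l^{\varepsilon_l}$ acts as the Dehn twist $T_\gamma$.

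### Step 1. Nonseparating curves, up to scalars

Let $\gamma$ be nonseparating. By Lemma 1(b), $\varphi$ permutes $\mathfrak p_{1,0}$ and $\mathfrak p_{0,1}$, since these are the prime annihilators of transcendence degree one. Both quotient rings are $\Bbbk[t^{\pm1}]$, whose automorphisms are the maps $t\mapsto \kappa t^{\pm1}$. It follows from (1) that
$$\varphi(\gamma^j)=\epsilon_\gamma\,u(\gamma)^j\,\gamma^{e_\gamma j},\qquad \epsilon_\gamma,e_\gamma\in\{\pm1\},\quad u(\gamma)\in\Bbbk^\times .$$

Suppose that $\alpha$ and $\beta$ meet once, positively. Then $[\alpha,\beta]=\alpha\beta$ is a nonseparating curve. Applying $\varphi$ and comparing homology classes gives $e_\alpha=e_\beta$. Any two nonseparating curves are joined by a chain of such pairs. So after composing with $\iota$ if necessary, all $e_\gamma$ equal $1$. The identity $[\alpha^2,\beta]=2[\alpha,[\alpha,\beta]]$ then gives $\epsilon_\alpha=1$.

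### Step 2. The scalars

By (5), oriented nonseparating curves satisfy
$$u(T_\gamma\delta)=u(\gamma)^{\gamma\cdot\delta}\,u(\delta).\tag{6}$$
Thus $u$ is twist-linear in the sense of Humphries–Johnson [HJ]. We check that it comes from a character of $\tilde H$.

Let $S^\circ$ be $S$ minus an open disc, and pull $u$ back to the nonseparating curves of $S^\circ$. Let $\tilde H^\circ\cong\mathbb Z^{2g+1}$ be the first homology of the unit tangent bundle of $S^\circ$, with fiber class $z$. Then $\tilde H=\tilde H^\circ/(2g-2)z$. We use two standard facts about tangent lifts [HJ]:

- they satisfy the additive form of (6);
- the lifts of the oriented boundary of a subsurface $\Sigma$ sum to $\pm\chi(\Sigma)z$.

The $2g+1$ Humphries curves contain a basis of $H$, and three of them bound a pair of pants. So their lifts form a basis of $\tilde H^\circ$. Choose the character $\chi^\circ$ of $\tilde H^\circ$ that agrees with $u$ on them. Their twists generate the mapping class group of $S^\circ$, which is transitive on oriented nonseparating curves. Hence (6) gives $u(\delta)=\chi^\circ(\vec\delta)$ for all such curves $\delta$.

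Pushing a nonseparating curve across the removed disc does not change $u$, and it changes the lift by $\pm(2g-2)z$. So $\chi^\circ$ descends to $\tilde H$. After composing with its inverse, we may assume that $\varphi$ fixes $A_\gamma$ pointwise for every nonseparating $\gamma$.

### Step 3. Separating curves

Let $\gamma$ be separating. Choose a curve $\delta$ that meets $\gamma$ twice and whose two arcs are nonseparating in their respective sides. Then $\delta$ and $T_\gamma^{\pm1}\delta$ are nonseparating, so $\varphi$ fixes them. In particular, $\varphi$ preserves $\mathfrak p_{1,1}$, the annihilator of $\delta$.

The module $M_{1,1}$ is free over $R=\Bbbk[t^{\pm1},s^{\pm1}]$, and $\delta$ belongs to a basis. The element $\gamma^j$ acts on it as $\pm j(t^j-s^j)$. By (5), $\varphi_{1,1}(r\delta)=\Theta(r)\delta$. It follows that $\Theta(R)\subset R$, that $\Theta(s)$ is a scalar times a monomial, and that $\Theta(t/s)=t/s$. If $\Theta(s)=s$, then $\Theta$ is the identity, and $\varphi$ fixes $A_\gamma$ pointwise.

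A regular neighborhood of $\gamma\cup\delta$ is a four-holed sphere $Q$. Write $\pi_1Q=\langle a,b,c,d\mid abcd=1\rangle$, with $\gamma=ab$ and $\delta=bc$. Name the crossings so that $t^k\delta=(ab)^kbc$ and $s^k\delta=(ba)^kbc$. As classes,
$$F:=s\delta=bd^{-1},\qquad F':=t^{-1}\delta=a^{-1}\cdot bcb^{-1}.$$
These are figure eights in the two pairs of pants $P$ and $P'$ into which the curve $bd$ cuts $Q$. By the choice of $\delta$, the complement of $P$ in $S$ is connected and has genus $g-2$.

**Case $g\ge3$.** Choose a nonseparating curve $a'$ in the complement of $P$. Along the curve $bd$, attach to $P$ a pair of pants that has $a'$ as a boundary component. This gives another four-holed sphere, identified with $Q$ by a homeomorphism fixing $P$.

The images $\gamma'$ and $\delta'$ of $\gamma$ and $\delta$ have homology classes $[a']+[b]$ and $-[a']-[d]$. Both are therefore nonseparating. The same class $F$ is obtained from $\delta'$ by inserting $\gamma'$ at one crossing. Applying (5) to $\gamma'$ shows that $F$ occurs in $\varphi(F)$ with coefficient $1$. Hence $\Theta(s)=s$.

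**Case $g=2$.** The element $\Theta(t-s)=(t/s-1)\Theta(s)$ must have the form $f(t)-f(s)$. So $\Theta(s)=\kappa s$ or $\Theta(s)=\kappa t^{-1}$ for some scalar $\kappa$.

Cutting $S$ along $bd$ gives a two-holed torus, the union of $P$ and $P'$. Model it on $\mathbb R^2/\mathbb Z^2$, with $b$ and $d^{-1}$ the horizontal circles at heights $0$ and $\frac12$, and with holes at $(\frac12,\frac14)$ and $(0,\frac34)$. Let $\alpha$ and $\beta$ be the lines of slopes $1$ and $-1$ through $(0,\frac14)$, with the same horizontal direction as $b$.

These two curves are nonseparating and cross twice with the same sign. The two smoothings are $F$ and $F'$. Thus $F+F'=\pm[\alpha,\beta]$ is fixed by $\varphi$. This gives $\Theta(s+t^{-1})=s+t^{-1}$, so $\kappa=1$. Therefore $\varphi$ acts on $A_\gamma$ either as the identity or as $\iota$.

By (5), the action of $\varphi$ on curves commutes with twists about nonseparating curves. These twists generate a group that is transitive on separating curves, so the same alternative holds for every separating $\gamma$. The composite of $\iota$ with the hyperelliptic involution fixes oriented nonseparating curves and reverses separating ones. After composing with it if necessary, we have $\varphi\in K_0$.

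### Step 4. Uniqueness and the last assertion

Suppose that an element of $\mathcal G$ lies in $K_0$. Its mapping class fixes all unoriented curves, so it is trivial or, in genus two, hyperelliptic. Comparing orientations on a nonseparating curve and on a separating curve shows that its component in $\operatorname{Mod}^\pm(S)\times\langle\iota\rangle$ is trivial. Its character is also trivial, because lifts of curves generate $\tilde H$. Since $K_0$ is normal, $\operatorname{Aut}\mathfrak g=K_0\rtimes\mathcal G$.

Let $K$ be the kernel of the action of $\operatorname{Aut}\mathfrak g$ on the set of curves. It preserves every function $i(\gamma,\cdot)$. Only finitely many classes have intersection numbers below a given bound with a fixed filling family of curves. So $K$ acts locally finitely on $\mathfrak g$.

Conversely, a normal subgroup that acts locally finitely has finite orbits on curves, since the $A_\gamma$ are linearly independent. Its image in the group of permutations of curves is therefore finite, and it is normalized by all mapping classes. A nonzero power of each Dehn twist then centralizes this image, so the image fixes every curve. Thus $K$ is the largest such subgroup. By Theorem B, the quotient by $K$ is the group stated in the theorem. ∎

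## 6. Proof of Theorem D

### 6.1 Functionals that vanish on brackets

We work first over $\mathbb C$. Let $\mathcal M_n$ be the moduli space of irreducible representations $\pi\to U(n)$. It is a symplectic manifold [G1] of finite volume [Hu]. On it, $\{\operatorname{tr}x,\operatorname{tr}y\}$ is a fixed nonzero multiple of $\operatorname{tr}[x,y]$ [G2]. Define
$$\eta_n(y)=\int_{\mathcal M_n}\operatorname{tr}y\qquad(y\in\hat{\mathfrak g}).$$

*We claim that $\eta_n([x,y])=0$ for all $x$ and $y$.* By linearity, it suffices to take $x=c\alpha+\bar c\alpha^{-1}$ for a loop $\alpha$ and $c\in\mathbb C$.

Remove a small disc away from $\alpha$, and put the base point on its boundary. The derivation $\sigma_x$ of the resulting free group algebra kills the boundary word. It also commutes with the conjugate-linear involution $a^*=a^{-1}$. It therefore defines a smooth conjugation-invariant vector field on the compact manifold $U(n)^{2g}$.

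The flow of this field is complete. It preserves the boundary word and preserves stabilizers under conjugation. So it induces a complete flow on $\mathcal M_n$, which is the Hamiltonian flow of $\operatorname{tr}x$ up to a constant factor. This flow preserves volume. Differentiating the integral of $\operatorname{tr}y$ along it proves the claim.

### 6.2 The abelianization

Let $S_1\subset S$ be a one-holed torus. Its fundamental group $\langle a_1,b_1\rangle$ is a retract of $\pi$: in the standard presentation, send $a_2\mapsto b_1$ and $b_2\mapsto a_1$, and kill the remaining handles. So for each $n\ge2$, the group $\pi$ has an $n$-dimensional unitary representation $\rho_n$ that is irreducible on $\pi_1S_1$.

By the Amitsur–Levitzki theorem, the standard polynomial of degree $2n-2$ vanishes on matrices of size less than $n$, but not on matrices of size $n$. It is multilinear, and $\rho_n(\pi_1S_1)$ spans the matrix algebra. So we can evaluate it on elements of $\pi_1S_1$ to obtain $v_n\in\mathbb Z[\pi_1S_1]$ with $\rho_n(v_n)\ne0$.

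Let $y_n\in\hat{\mathfrak g}$ be the image of $v_n^*v_n$. All terms of $v_n$ are homologous, so $y_n$ is an integral combination of null-homologous loops in $S_1$. The function $\operatorname{tr}y_n$ is nonnegative on unitary representations, and it is positive at $\rho_n$. Hence
$$\eta_m(y_n)=0\quad(m<n),\qquad\eta_n(y_n)>0 .$$
The $y_n$ are therefore linearly independent modulo $[\hat{\mathfrak g},\hat{\mathfrak g}]$. This holds over $\mathbb C$, hence over $\mathbb Q$, and hence over $\Bbbk$. Removing the trivial class loses at most one dimension.

So the null-homologous loops in $S_1$ span an infinite-dimensional subspace $V$ of $\mathfrak g/[\mathfrak g,\mathfrak g]$. This proves the first assertion of Theorem D.

### 6.3 Automorphisms that fix all simple curves

Let $\Delta:\mathfrak g\to\mathfrak g\otimes\mathfrak g$ be Turaev's cobracket. It splits a generic loop into two loops at each double point and antisymmetrizes, discarding trivial loops. It satisfies the cocycle identity $\Delta[x,y]=x\cdot\Delta y-y\cdot\Delta x$ [Tu].

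Let $\eta$ be a functional on $\mathfrak g/[\mathfrak g,\mathfrak g]$ supported in homology degree $0\in H$, and put
$$d_\eta=(\eta\otimes1)\Delta .$$
By the cocycle identity, $d_\eta$ is a derivation. It lowers the number of double points, so it is locally nilpotent. It kills every $A_\gamma$, because $\Delta$ does. Hence $\exp d_\eta\in K_0$.

It remains to show that the $d_\eta$ span an infinite-dimensional space. Let $y$ be a generic, essential, null-homologous loop in $S_1$. Let $\beta$ be a nonseparating curve disjoint from $S_1$. Join $y$ to $\beta$ by an embedded arc whose interior misses both. Form the band sums $z_+$ and $z_-$ along this arc, using an untwisted band and a half-twisted band respectively.

The double points of $z_+$ are those of $y$. The loop $z_-$ has one further double point, at which it splits into $y$ and $\beta^{\pm1}$.

At a double point of $y$, each of $z_+$ and $z_-$ splits into the same subloop of $y$ and a loop that runs along $\beta^{\pm1}$. The latter loop is homologically nontrivial, so $\eta$ kills it. Such a double point therefore contributes the same amount to the sum of the coefficients of $d_\eta z_+$ as to that of $d_\eta z_-$.

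It follows that the coefficients of $d_\eta(z_--z_+)$ sum to $\pm\eta(y)$. Thus $d_\eta=0$ forces $\eta|_V=0$. Since $V$ is infinite-dimensional, so is the space of derivations $d_\eta$. ∎

**Example.** Let $\eta$ take the value $1$ on null-homologous classes and $0$ on all others. It kills brackets, since $\eta([x,y])$ is either zero or the algebraic intersection number of two opposite homology classes. Then $\exp d_\eta$ fixes every simple closed curve. It sends a figure eight $z$ with lobes $\partial S_1$ and $\beta$ to $z\pm\beta$.

## References

[AS] D. Auroux, I. Smith, *Fukaya categories of surfaces, spherical objects and mapping class groups*, Forum Math. Sigma 9 (2021).

[B] G. Baumslag, *On generalised free products*, Math. Z. 78 (1962).

[C] M. Chas, *Minimal intersection of curves on surfaces*, Geom. Dedicata 144 (2010); arXiv:0706.2439.

[CG] M. Chas, S. Gadgil, *The extended Goldman bracket determines intersection numbers for surfaces and orbifolds*, Algebr. Geom. Topol. 16 (2016).

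[CKa] M. Chas, A. Kabiraj, *Turaev cobracket, synthetic geometry and applications*, arXiv:2610.17235.

[CKr] M. Chas, F. Krongold, *An algebraic characterization of simple closed curves on surfaces with boundary*, J. Topol. Anal. 2 (2010).

[CS] M. Chas, D. Sullivan, *String topology*, arXiv:math/9911159.

[E] P. Etingof, *Casimirs of the Goldman Lie algebra of a closed surface*, Int. Math. Res. Not. (2006).

[FM] B. Farb, D. Margalit, *A Primer on Mapping Class Groups*, Princeton University Press, 2012.

[Ga] S. Gadgil, *The Goldman bracket characterizes homeomorphisms*, arXiv:1109.1395.

[G1] W. Goldman, *The symplectic nature of fundamental groups of surfaces*, Adv. Math. 54 (1984).

[G2] W. Goldman, *Invariant functions on Lie groups and Hamiltonian flows of surface group representations*, Invent. Math. 85 (1986).

[Hu] J. Huebschmann, *Symplectic and Poisson structures of certain moduli spaces I*, Duke Math. J. 80 (1995).

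[HJ] S. Humphries, D. Johnson, *A generalization of winding number functions on surfaces*, Proc. London Math. Soc. 58 (1989).

[I] N. Ivanov, *Automorphisms of complexes of curves and of Teichmüller spaces*, Int. Math. Res. Not. (1997).

[Ka] A. Kabiraj, *Center of the Goldman Lie algebra*, Algebr. Geom. Topol. 16 (2016).

[KK] N. Kawazumi, Y. Kuno, *The Goldman–Turaev Lie bialgebra and the Johnson homomorphisms*, arXiv:1304.1885.

[KKT] N. Kawazumi, Y. Kuno, K. Toda, *Generators of the homological Goldman Lie algebra*, Osaka J. Math. 51 (2014); arXiv:1207.4572.

[L] F. Luo, *Automorphisms of the complex of curves*, Topology 39 (2000).

[MS] J. Marché, C.-L. Simon, *Automorphisms of character varieties*, Ann. H. Lebesgue 4 (2021).

[P] C. Procesi, *The invariant theory of $n\times n$ matrices*, Adv. Math. 19 (1976).

[RBC] A. Rapinchuk, V. Benyash-Krivetz, V. Chernousov, *Representation varieties of the fundamental groups of compact orientable surfaces*, Israel J. Math. 93 (1996).

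[So] A. Sourour, *A factorization theorem for matrices*, Linear Multilinear Algebra 19 (1986).

[St] P. Stebe, *Conjugacy separability of certain Fuchsian groups*, Trans. Amer. Math. Soc. 163 (1972).

[Ta] F. Tabing, *Computations of the structure of the Goldman Lie algebra for the torus*, arXiv:1611.04676.

[Tu] V. Turaev, *Skein quantization of Poisson algebras of loops on surfaces*, Ann. Sci. École Norm. Sup. 24 (1991).

[V] D. Vaintrob, *The string topology BV algebra, Hochschild cohomology and the Goldman bracket on surfaces*, arXiv:math/0702859.
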